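\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\GL}{\mathrm{GL}^+(2,\R)}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\eps}{\varepsilon}
\newcommand{\case}[1]{\medskip\noindent\underline{\em #1}}

\title{Nonarithmetic Affine Manifolds in Genus $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

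\begin{document}
\maketitle

\begin{abstract}
We classify the orbit closures of translation surfaces in genus three that are neither closed orbits nor loci of torus covers. Apart from strata, hyperelliptic loci, Prym loci, Prym eigenform loci, and double covers of loci in genus two, there is exactly one. It is a three-dimensional family of $1$-forms on plane quartics, and its field of definition is $\Q(\sqrt2)$. In particular, an orbit closure in genus three with cubic field of definition is a closed orbit.
\end{abstract}

\tableofcontents

\section{Introduction}

A translation surface is a pair $(X,\omega)$, where $\omega$ is a nonzero holomorphic $1$-form on a compact Riemann surface $X$. The group $\GL$ acts on each stratum $\cH(\kappa)$ of the moduli space of such pairs. By \cite{EM,EMM,Fi2}, every orbit closure is an algebraic variety that is linear in period coordinates. Such a variety is called an \emph{affine manifold}. These theorems do not say which affine manifolds exist. In genus two, McMullen \cite{Mc1} determined the closure of every orbit that is not closed (see also \cite{Ca}). No such list has been available in any higher genus.

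This paper gives the list in genus three.

\begin{MainThm}\label{thm:A}
Let $(X,\omega)\in\cH(\kappa)$ have genus three. Suppose that its $\GL$-orbit is not closed and that it is not a branched cover of a flat torus. Then its orbit closure is an irreducible component of one of the following:
\begin{enumerate}
\item $\cH(\kappa)$, or its intersection with the hyperelliptic locus, the Prym locus, or both;
\item a Prym eigenform locus of nonsquare discriminant in $\cH^{\rm odd}(2,2)$, $\cH(2,1^2)$, or $\cH(1^4)$;
\item the locus of unramified double covers of the eigenforms of a given nonsquare discriminant in $\cH(1,1)$;
\item the \emph{silver locus} $\cS\subset\cH(1^4)$, defined in Section~\ref{sec:statement}.
\end{enumerate}
\end{MainThm}

The locus in the last item appears to be new.

Two invariants introduced by Wright \cite{Wr1,Wr2} organize the problem: the \emph{rank} and the \emph{field of definition}. In genus three, the orbit closures of rank three were classified by Mirzakhani and Wright \cite{MW2}. Those of rank two were classified by Aulicino, Nguyen, and Wright in a series of papers \cite{NW,ANW,AN1,AN2}, and Apisa \cite{Ap2} later found a shorter proof. These results account for the first item. An orbit closure of rank one is called \emph{arithmetic} if its field of definition is $\Q$, and then it consists of torus covers. What remains is the nonarithmetic case of rank one.

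In strata with two zeros this case was settled by Apisa \cite{Ap1} and Ygouf \cite{Yg}. Lanneau and Nguyen \cite{LN} proved that an orbit in a three-dimensional Prym eigenform locus is closed or dense in a component. The theorem of Eskin, Filip, and Wright \cite{EFW} implies that only finitely many exceptional nonarithmetic loci can exist, but it does not identify them. We treat $\cH(2,1^2)$ and $\cH(1^4)$. The new difficulty in these strata is that the zeros could move relative to one another with velocities in any algebraic ratio. The silver locus shows that an irrational ratio does occur.

The earlier classifications in genus three rest on cylinder deformations. We use cylinders only once, and we enumerate no cylinder diagrams. Instead we use Filip's theorem \cite{Fi2} that the Galois conjugates of the linear equations of an affine manifold are satisfied by other holomorphic forms on $X$. When zeros of $\omega$ collide, the relative periods of these forms can be computed asymptotically from a rational function that models the collision. The critical values of this function are the velocities of the zeros, and the computation produces their Galois conjugates. Comparing the two gives equations that can be solved by hand. The expansions themselves are of the classical kind found in \cite{Fay,Ya}.

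Theorem~\ref{thm:A} does not classify the closed orbits in genus three (see \cite{BHM} for finiteness results), nor the connected components of the loci of torus covers.

\subsection{Statement of the Main Result}\label{sec:statement}

A \emph{Prym involution} of a genus three surface $(X,\omega)$ is a holomorphic involution $J$ with four fixed points such that $J^*\omega=-\omega$. The surfaces that have one form the \emph{Prym locus}. Such a surface is a \emph{Prym eigenform} of discriminant $D$ if its Prym variety has real multiplication by the quadratic order of discriminant $D$, with $\omega$ as an eigenform \cite{Mc3}. The Prym eigenform loci have dimension three in $\cH(2,1^2)$ and dimension four in $\cH(1^4)$.

For $a,b\in\C$, consider the plane quartic
\begin{equation}\label{eq:quartic}
F(x,z)=z^4-4(x^2+1)z^2+2(x^2+1)^2-ax^3-bx=0 .
\end{equation}
The \emph{silver locus} $\cS$ is the closure in $\cH(1^4)$ of the set of nonzero multiples of $x\,dx/F_z$ on the smooth quartics of this form. It is named after the silver ratio $1+\sqrt2$.

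\begin{theorem}\label{thm:silver}
The locus $\cS$ is an affine manifold of dimension three and rank one, with field of definition $\Q(\sqrt2)$. It contains the surfaces obtained by gluing the tori
$$\R^2/\Z^2\qquad\text{and}\qquad \R^2/\big(\tfrac1{\sqrt2}\Z\oplus\sqrt2\,\Z\big)$$
along two short parallel slits whose lengths have ratio $1+\sqrt2$. The slits are centered at $(0,0)$ and $(\frac12,0)$ on the first torus, and at $(0,0)$ and $(0,\frac1{\sqrt2})$ on the second.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $\cM$ be a nonarithmetic rank one affine manifold in $\cH(2,1^2)$ or $\cH(1^4)$ that is not a closed orbit.
\begin{itemize}
\item If $\cM\subset\cH(2,1^2)$, then $\cM$ is a component of a Prym eigenform locus.
\item If $\cM\subset\cH(1^4)$, then $\cM$ is a component of a Prym eigenform locus, or a component of the locus of unramified double covers of an eigenform locus in $\cH(1,1)$, or $\cM=\cS$.
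\end{itemize}
\end{theorem}

Theorem~\ref{thm:A} follows by combining Theorem~\ref{thm:main} with \cite{MW2} in rank three, \cite{AN2} in rank two, and Theorem~\ref{thm:twozeros} below for strata with at most two zeros. The following consequence extends a result of Hubert, Lanneau, and M\"oller \cite{HLM} on the Arnoux--Yoccoz surface.

\begin{corollary}
Suppose that the Veech group of a genus three translation surface contains a hyperbolic element whose trace has degree three. Then the orbit of the surface is closed, or dense in a component of its stratum, or dense in a component of the hyperelliptic locus of its stratum.
\end{corollary}

\begin{proof}
The plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ is an eigenspace, with cubic eigenvalue, of an integral endomorphism of $H^1(X;\R)$. Its field of definition is therefore cubic, and it lies in no proper rational subspace. This excludes torus covers and all the other loci in Theorem~\ref{thm:A}.
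\end{proof}

\subsection{Outline}

Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:silver} we show that $\cS$ is an affine manifold. Section~\ref{sec:collapse} describes an affine manifold near a collision of zeros and proves the period identity on which everything else depends (Lemma~\ref{lm:key}).

In Section~\ref{sec:cubic} we rule out cubic fields, using a collision that does not lower the genus. For a quadratic field the Jacobian has an elliptic factor. In Section~\ref{sec:prym} we make this factor degenerate, and deduce from the limit that there is a Prym involution. In Section~\ref{sec:principal} we study the same limit to higher order and find all nonarithmetic affine manifolds of dimension three in the Prym locus of $\cH(1^4)$.

\section{Preliminaries}\label{sec:prelim}

From now on $\cM$ is a rank one affine manifold in genus three that is not a closed orbit, and its field of definition $\bk$ is not $\Q$. We pass to a finite cover whenever this is needed to label the zeros or to separate the branches of $\cM$.

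\medskip
\noindent\textbf{Tangent Spaces:} Let $\Sigma$ be the set of zeros of $\omega$, and let $T\subset H^1(X,\Sigma;\R)$ be the real tangent space of $\cM$. Its image $L$ in $H^1(X;\R)$ is spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. The kernel $V$ of $T\to L$ is nonzero, and $\dim\cM=2+\dim V$. We view the elements of $V$ as functions $p\mapsto v_p$ on $\Sigma$, defined up to an additive constant. The spaces $T$, $L$, and $V$ are defined over $\bk$. A superscript $\sigma$ denotes conjugation by an embedding $\sigma$ of $\bk$.

\begin{theorem}[\cite{Wr1,Fi1,Fi2}]\label{thm:filip}
The field $\bk$ is totally real, and there is a flat, symplectically orthogonal decomposition into real Hodge structures
$$H^1(X;\R)=\Big(\bigoplus_{\sigma:\bk\to\R}L^\sigma\Big)\oplus W,$$
with $W$ defined over $\Q$. For each $\sigma$, a holomorphic form $\omega_\sigma$ spanning the $(1,0)$-part of $L^\sigma$ has its relative cohomology class in $T^\sigma\otimes\C$.
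\end{theorem}

The last assertion is Filip's twisted torsion theorem, expressed in terms of periods. By Theorem~\ref{thm:filip}, either $\bk$ is cubic and $W=0$, or $\bk$ is quadratic and $\dim W=2$. In the second case the Jacobian is isogenous to $A\times E$, where $A$ is an abelian surface with real multiplication and $E$ is an elliptic curve.

\begin{lemma}\label{lm:basic}
\begin{enumerate}
\item[(a)] A closed curve with zero $\omega$-period is annihilated by every $L^\sigma$, and its Poincar\'e dual lies in $W$.
\item[(b)] Two integral classes in $W$ cannot have intersection number $1$. If two have intersection number $2$, then every surface in $\cM$ has a Prym involution whose invariant cohomology is $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by Galois conjugation. For (b), the Hodge structure $W\cap H^1(X;\Z)$ defines a holomorphic map from $X$ to an elliptic curve. Its degree is the intersection number of an oriented basis of this lattice, and is constant on $\cM$. The degree cannot be one. If it is two, the deck transformation is the required involution.
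\end{proof}

\noindent\textbf{Known Classifications:} We use the following results.

\begin{theorem}[\cite{Ap1,Yg}]\label{thm:twozeros}
If the surfaces in $\cM$ have at most two zeros, then $\cM$ is a component of a Prym eigenform locus in $\cH^{\rm odd}(2,2)$. In particular, $\bk$ is quadratic.
\end{theorem}

\begin{theorem}[\cite{Mc1,Mc2,Mo}]\label{thm:genus2}
Consider an eigenform of nonsquare discriminant in genus two.
\begin{enumerate}
\item[(a)] If it has a double zero, its orbit is closed. The only other closed orbit is that of the \emph{decagon form} $d\mathsf x/\mathsf y$ on $\mathsf y^2=\mathsf x^6-\mathsf x$.
\item[(b)] If its orbit is not closed, it is dense in the eigenform locus of that discriminant, which contains forms with a double zero.
\item[(c)] If its orbit is closed, every point with finite orbit under the affine group is a Weierstrass point or a zero.
\end{enumerate}
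\end{theorem}

\begin{theorem}[\cite{Au,ABN}]\label{thm:exponent}
An affine manifold in genus three that is not a closed orbit has no zero Lyapunov exponent. In particular, if $\bk$ is quadratic, then the $j$-invariant of $E$ is not constant on $\cM$.
\end{theorem}

\begin{theorem}[{\cite[Thm. 2.7]{MW1}}]\label{thm:boundary}
Suppose that a path in $\cM$ converges to a surface of genus three by shrinking some saddle connections. Then the limit lies in an affine manifold whose real tangent space is the annihilator in $T$ of those saddle connections.
\end{theorem}

\noindent\textbf{Elliptic Functions:} Let $\wp$ and $\zeta$ be the Weierstrass functions of a flat torus $\C/\Lambda$. There is a unique constant $G$ for which
$$\zeta^*(u)=\zeta(u)-Gu-\pi\bar u/\Area(\C/\Lambda)$$
is periodic. The function $\zeta^*$ is odd, so it vanishes at the points of order two. The form $(\zeta^*(u-x)-\zeta^*(u-y))\,du$ is the unique form with simple poles of residues $1,-1$ at $x,y$ and imaginary periods. At both poles, the constant term of its Laurent expansion is $-\zeta^*(x-y)$.

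To \emph{stretch} a periodic direction is to rotate it to the horizontal and then multiply vertical lengths by a factor tending to infinity. Let $c$ be the circumference in that direction. For a point $\xi\ne0$ of the torus, let $h\in[0,1)$ be its height as a fraction of the height of the torus. The classical $q$-expansions give the following limits under stretching:
\begin{equation}\label{eq:zeta}
\zeta^*(\xi)\to\frac{2\pi i}{c}\Big(h-\frac12\Big)\ \text{ if }h\neq0,\qquad
\zeta^*(\xi)\to\frac\pi c\cot\frac{\pi\xi}c\ \text{ if }h=0,
\end{equation}
and, when $\xi$ has order two,
\begin{equation}\label{eq:wp}
G\to\frac{\pi^2}{3c^2},\qquad \wp(\xi)\to-\frac{\pi^2}{3c^2}\ \text{ if }h\ne0,\qquad \wp(\xi)\to\frac{2\pi^2}{3c^2}\ \text{ if }h=0 .
\end{equation}

\section{The Silver Locus}\label{sec:silver}

The quartics \eqref{eq:quartic} are isomorphic to their own duals under the bigonal construction \cite{Pa,Ba}. Their equation is of the dihedral type used by Eskin, McMullen, Mukamel, and Wright \cite{EMMW} to construct loci of rank two. As in that paper, we prove invariance by counting dimensions.

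\begin{proposition}\label{prop:silver}
The locus $\cS$ is an affine manifold of dimension three and rank one, with field of definition $\Q(\sqrt2)$. It lies in the Prym locus, and its general member is not hyperelliptic.
\end{proposition}

\begin{proof}
For $a=b=0$ the quartic is a union of two conics, singular only at $(\pm i,0)$. These are not base points of the family, so the general member $X$ is smooth by Bertini's theorem. The zeros of $\omega=x\,dx/F_z$ are the four points with $x=0$, and $J(x,z)=(x,-z)$ is a Prym involution.

An isomorphism between two members is projective linear. If it commutes with $J$ and preserves the line $x=0$, then it preserves the pair of lines $x^2+1=0$, so it has the form $(x,z)\mapsto(\pm x,\pm z)$. Hence $(X,\C\omega)$ determines $(a,b)$ up to finitely many choices, and $\cS$ is irreducible of dimension three.

Put $q=x^2+1$ and $r=ax^3+bx$. If $\pm z,\pm z'$ are the roots of $F(x,\cdot)$, then
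$$z^2+z'^2=4q,\qquad z^2z'^2=2q^2-r,\qquad F_z(x,z)=2z(z^2-z'^2).$$
The squares of $(z'\pm z)/\sqrt2$ have sum $4q$ and product $2q^2+r$. As $q$ is even and $r$ is odd, these two numbers are roots of $F(-x,\cdot)$. The normalized curve of triples $(x,z,z')$ therefore has two maps of degree two to $X$,
$$\pi_1=(x,z),\qquad \pi_2=\big(-x,(z'-z)/\sqrt2\big).$$
Since $\pi_1^{-1}(\Sigma)=\pi_2^{-1}(\Sigma)$, the operator $\Phi=\pi_{1*}\pi_2^*$ acts on $H^1(X,\Sigma;\Z)$. It commutes with $J$, and
$$\Phi\omega=\frac{x\,dx}{2\sqrt2\,zz'}\Big(\frac1{z-z'}-\frac1{z+z'}\Big)=\sqrt2\,\omega .$$

The $J$-anti-invariant part of $H^1(X,\Sigma;\R)$ has dimension six. The eigenspaces of $\Phi$ in it for $\sqrt2$ and $-\sqrt2$ are Galois conjugate, so each has dimension at most three. Near a general point $\Phi$ is constant in period coordinates, and so $\cS$ coincides there with the complexified $\sqrt2$-eigenspace. Thus $\cS$ is an algebraic variety given locally by real linear equations, and it is $\GL$-invariant. Its field of definition is $\Q(\sqrt2)$, and its rank is one because its dimension is less than four.
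\end{proof}

\section{Collapsing Zeros}\label{sec:collapse}

A \emph{degeneration} of $\cM$ is a path $(X_t,\omega_t)$ in $\cM$ with the following two properties. As $t\to0$ it converges to a nonzero stable differential $(X_0,\omega_0)$ outside the stratum, and $\omega_t$ has zero period on every vanishing cycle.

Let $C$ be the normalization of the union of the components of $X_0$ on which $\omega_0\neq0$. Then $(C,\omega_0)$ is a closed translation surface, possibly disconnected. Let $Z\subset C$ consist of the zeros of $\omega_0$ and the points lying over nodes. Near $x\in Z$ put $u_x=\int_x\omega_0$, and let $N_x\geq1$ be the order of vanishing of $u_x$. Fix a small $\delta>0$, and let $\gamma_x$ be the positively oriented circle $|u_x|=\delta$.

\begin{lemma}\label{lm:structure}
For small $t$ there are $g_t\to\mathrm{id}$ in $\GL$ and $v_t\to0$ in $V\otimes\C$ with the following property. The surface $X_t$ is obtained from $g_tC$ by removing the discs $|u_x|<\delta$ and gluing in connected planar branched covers $u:U_j\to\{|u|<\delta\}$, where $\omega_t=du$ on $U_j$ and $u|_\Sigma=v_t$.

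For any $g\in\GL$, the same surgery on $gC$ gives a surface in $\cM$ when $\delta$ and $t$ are small enough.
\end{lemma}

\begin{proof}
In a plumbing annulus $\omega_t$ is exact, and its Laurent expansion shows that a primitive converges uniformly. Hence the relative classes $[\omega_t]$ converge to a class $[\omega_0]\in T\otimes\C$. Since $C$ has positive area, the real and imaginary parts of $[\omega_0]$ span a complement of $V$ in $T$. We can therefore write
$$[\omega_t]=g_t[\omega_0]+v_t,\qquad g_t\to\mathrm{id},\quad v_t\to0 .$$

Cut $X_t$ along curves converging to the $\gamma_x$, and let $U_j$ be the pieces on the inner sides. The class $[\omega_0]$ vanishes on every relative cycle in $U_j$. So $\omega_t$ has a primitive $u$ on $U_j$, and we may normalize it to agree with $v_t$ on the zeros. By Lemma~\ref{lm:basic}, $U_j$ contains no two closed curves with intersection number one, so it is planar.

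The function $u$ converges uniformly to $u_x$ on the disc around $x$, and to $0$ on the components where $\omega_0=0$. After a small adjustment of the cuts, it is a proper map onto $\{|u|<\delta\}$. Replace the $U_j$ by discs branched only over $0$. This gives a marked surface close to $(C,Z)$ with relative periods $g_t[\omega_0]$, which must be $g_tC$.

The same surgery on $gC$ gives a surface with periods $g[\omega_0]+v_t\in T\otimes\C$. Moving $g$ along a path from $g_t$ keeps this surface in $\cM$, because $\cM$ is closed and locally linear.
\end{proof}

For the rest of this section assume that $\dim V=1$, and let $v\in\bk^\Sigma$ represent a generator. Then $v_t$ is a multiple of $v$. It is nonzero, since otherwise each $U_j$ would be a disc with one zero and the limit would lie in the stratum. Fix a small $t$, divide $u$ by this multiple, and complete each $U_j$ to a sphere $S_j$. We obtain rational functions
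$$R_j:S_j\to\mathbb P^1 .$$
Their poles correspond to the points of $Z$, and the pole corresponding to $x$ has order $N_x$. Their remaining critical points correspond to $\Sigma$, and the critical values are
$$R_j(p)=v_p .$$
In particular, \emph{the finite critical values are real}. Any representative $v$ may be used; adding a constant to $v$ adds it to every $R_j$.

For $g\in\GL$ and small $s\neq0$, let $X(g,s)$ be the surface obtained from $gC$ by gluing in $U=\bigsqcup_j\{|sR_j|\leq\delta\}$ according to $u_x=sR_j$. The $N_x$-th roots needed for the gluing are chosen by continuity. This surface has periods $g[\omega_0]+sv$. So the surfaces $X(g,s)$ lie in $\cM$ and fill an open subset of it. We call this family a \emph{collapse} of $\cM$.

We now fix $g$, write $C$ for $gC$, and let $s\to0$ through a sequence of positive numbers. Every identity obtained in this way holds for all $g$.

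\subsection{The Period Identity}

Let $\psi$ be a meromorphic form on $C$ with poles in $Z$ and no residues, and let $w_x$ be a primitive of $\psi$ near each $x\in Z$. When $\psi$ is holomorphic we always take $w_x(x)=0$. Let $\chi_x$ be a cutoff function equal to $1$ near the closed disc bounded by $\gamma_x$. The closed form $\psi-\sum d(\chi_xw_x)$, extended by zero on $U$, defines a class $[\psi]\in H^1(X,\Sigma;\C)$.

The form $\omega_\sigma$ on $X(g,s)$ has zero period on each $\gamma_x$, by Lemma~\ref{lm:basic}. After scaling and passing to a subsequence, it converges to a nonzero holomorphic form $\alpha_\sigma$ on $C$. Its relative periods converge as in Lemma~\ref{lm:structure}, so Theorem~\ref{thm:filip} gives
$$[\alpha_\sigma]\in T^\sigma\otimes\C .$$
In particular, the forms $\alpha_\sigma$ are linearly independent. We take $\alpha_{\rm id}=\omega_0$.

Let $\langle\ ,\ \rangle$ denote the wedge pairing between $H^1(X,\Sigma)$ and $H^1(X\setminus\Sigma)$. A \emph{logarithmic form} on $X$ is a meromorphic form with at most simple poles, all in $\Sigma$.

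\begin{lemma}\label{lm:key}
Let $\psi$ and $w_x$ be as above, and let $\varphi$ be a holomorphic function on $U$. All three may depend on $s$.
\begin{enumerate}
\item[(a)] If $\beta$ is a logarithmic form on $X(g,s)$ and $\langle[\psi],\beta\rangle=0$, then
$$2\pi i\sum_{p\in\Sigma}\varphi(p)\Res_p\beta=\sum_{x\in Z}\int_{\gamma_x}(\varphi-w_x)\,\beta .$$
\item[(b)] If $\sum r_p=\sum r_pv_p^\sigma=0$, then there are logarithmic forms $\beta_s$ with residues $r_p$ that annihilate $T^\sigma$. They converge on $C\setminus Z$ to a form with at most simple poles.
\item[(c)] If $[\psi]\in T^\sigma\otimes\C$, then the distance from $\varphi|_\Sigma$ to the span of $1$ and $v^\sigma$ in $\C^\Sigma$ is $O\big(\max_x\sup_{\gamma_x}|\varphi-w_x|\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Stokes' theorem, $\langle[\psi],\beta\rangle=\sum\int_{\gamma_x}w_x\beta$. Subtract this from the residue theorem for $\varphi\beta$ on $U$.

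(b) Logarithmic forms make up a vector bundle over the moduli space of stable pointed curves, and the residues at the marked points can be prescribed freely, subject to having sum zero. So there is a convergent family $\beta_s$ with residues $r_p$. It annihilates $v^\sigma$ by hypothesis, and it annihilates the class of every holomorphic form on $X(g,s)$.

For small $s$, the classes $v^\sigma$, $[\omega_\sigma]$, and $\overline{[\alpha_\sigma]}$ are a basis of $T^\sigma\otimes\C$. The pairing of $\overline{[\alpha_\sigma]}$ with $\beta_s$ converges, and its pairing with $\omega_\sigma$ converges to $\int_C\bar\alpha_\sigma\wedge\alpha_\sigma\neq0$. So we may subtract a convergent multiple of $\omega_\sigma$ from $\beta_s$ to make it annihilate all of $T^\sigma$.

(c) Apply (a) to the forms given by (b).
\end{proof}

\noindent\textbf{Slits:} We call $S_j$ a \emph{slit} if $R_j$ has exactly two poles $x,y$ and both are simple. Up to an additive constant, $R_j=\frac\ell2(z+1/z)$ with $\ell\in\R\setminus\{0\}$, and the surgery is the usual gluing along two segments of holonomy $2s\ell$. Suppose that the constant is zero and that $x$ corresponds to $z=\infty$. Put $\lambda=s\ell z/2$ and $\mu=s\ell/(2z)$, so that $u=\lambda+\mu$. Then
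\begin{equation}\label{eq:slit0}
\mu=\frac{s^2\ell^2}{4u}+O(s^4)\ \text{ on }\gamma_x,\qquad \lambda=\mu=\pm\frac{s\ell}2\ \text{ at the two zeros}.
\end{equation}
For holomorphic $\psi$ let $f=\psi/\omega_0$. Regard $w_x$ and $w_y$ as power series in $u_x$ and $u_y$. Unless we say otherwise, on a slit we take $\varphi=w_x(\lambda)+w_y(\mu)$. Then
\begin{equation}\label{eq:slit}
\begin{aligned}
\varphi-w_x&=\frac{s^2\ell^2}{4u}\big(f(y)-f\big)+O(s^4)&&\text{on }\gamma_x,\\
\varphi&=\pm\frac{s\ell}2\big(f(x)+f(y)\big)+O(s^2)&&\text{at the two zeros},
\end{aligned}
\end{equation}
and symmetrically on $\gamma_y$.

\section{Cubic Fields}\label{sec:cubic}

The goal of this section is the following.

\begin{proposition}\label{prop:cubic}
The field $\bk$ is not cubic.
\end{proposition}

Throughout the section we assume that $\bk$ is cubic. By Lemma~\ref{lm:basic}, a closed curve with zero period is then null-homologous.

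\subsection{Getting a Limit of Genus Three}

Let $X\in\cM$ be horizontally periodic. Let $\Pi\subset V$ be the open convex polyhedron of vectors $v$ such that $|\gamma|+v(\gamma)>0$ for every horizontal saddle connection $\gamma$. For $v\in\Pi$ there is a surface $X+v\in\cM$ with the same cylinder diagram, heights, and circumferences. For a proper face $F$ of $\Pi$, let $\Gamma_F$ be the graph formed by the horizontal saddle connections whose length vanishes on $F$.

\begin{lemma}\label{lm:threetori}
If $\Gamma_F$ is not a forest, then its first Betti number is two, and shrinking it splits $X$ into three tori with at most four marked points in total.
\end{lemma}

\begin{proof}
The cycles of $\Gamma_F$ have zero period, so they are null-homologous. A regular neighborhood of $\Gamma_F$ is therefore planar, and each of its boundary curves separates $X$. Shrinking $\Gamma_F$ gives a translation surface $(C,\omega_0)$ with $b_1(\Gamma_F)+1\geq2$ components and total genus three. Each boundary curve becomes a marked point. One of the components, say $C_1$, is a torus.

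For every $g$, the Jacobian of $gC$ is a limit of Jacobians of surfaces in $\cM$. So $H^1(gC;\R)=\bigoplus L^\sigma$ is a decomposition of Hodge structures. Restriction $L\to H^1(C_1;\R)$ is an isomorphism, and by conjugation so is $L^\sigma\to H^1(C_1;\R)$. Hence the Hodge structures $L^\sigma$ and $L$ move with the same hyperbolic speed under the Teichm\"uller flow.

Let $\alpha$ span the $(1,0)$-part of $L^\sigma$ on $C$. By the Ahlfors--Rauch formula, the ratio of the two speeds is
$$\Big|\int_C\alpha^2\,\bar\omega_0/\omega_0\Big|\Big/\int_C|\alpha|^2 .$$
This equals one only if $\alpha/\omega_0$ is constant on each component. As $\sigma$ varies, the forms $\alpha$ span the holomorphic forms on $C$. So every component is a torus, and $b_1(\Gamma_F)=2$.

No component of $\Gamma_F$ is a tree, since a tree would shrink to a cone point. A component with first Betti number $b$ has $b+1$ boundary curves, so there are at most four in all.
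\end{proof}

\begin{lemma}\label{lm:forest}
There are a horizontally periodic $X\in\cM$ and a face $F$ of codimension one such that $\Gamma_F$ is a forest.
\end{lemma}

\begin{proof}
By \cite{SW}, $\cM$ contains a horizontally periodic surface $X$. We first arrange that $\Pi\neq V$. Suppose that $\Pi=V$, and let $v\in V$ be nonzero. Adding a complex multiple of $v$ changes only the twists and heights of the horizontal cylinders. Add a real multiple so that no relative cycle $\gamma$ with $v(\gamma)\neq0$ has imaginary period. Then add an imaginary multiple until some height first becomes zero. No saddle connection shrinks to a point, so the result is a horizontally periodic surface in $\cM$. It has a horizontal saddle connection on which $v$ is nonzero. Thus we may assume that $\Pi$ has a face $F$ of codimension one.

Suppose that $\Gamma_F$ is not a forest, and apply Lemma~\ref{lm:threetori}. The horizontal saddle connections outside $\Gamma_F$ become the horizontal arcs leaving the marked points to the right, so there are at most four of them. Two of the tori have only one marked point. On such a torus the arc is crossed once by a closed curve that meets no other horizontal saddle connection. Hence at most two of the saddle connections outside $\Gamma_F$ can belong to null-homologous horizontal cycles.

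Follow the ray from a point in the relative interior of $F$ through $0$. Along it the edges of $\Gamma_F$ get longer. The circumferences are constant, so some other edge gets shorter, and the ray leaves $\Pi$. Let $F'$ be a face of codimension one containing the exit point. Then $\Gamma_{F'}$ has no edge in common with $\Gamma_F$, so its cycles use at most two edges. It has no loops, because a loop has constant length. Thus $b_1(\Gamma_{F'})\leq1$, and $\Gamma_{F'}$ is a forest by Lemma~\ref{lm:threetori}.
\end{proof}

\subsection{Polynomial Collapses}

Assume that $\dim V=1$, and consider a collapse in which $C$ is connected of genus three. Each $R_j$ has a single pole $x$, and we write it as a polynomial
$$R_x=z^{N_x}+O(z^{N_x-2}).$$
The sum of its critical points, counted with multiplicity, is zero. Define the Faber polynomials $Q_{x,b}$ and the constants $c_{x,b}$ by the expansion at infinity
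$$R_x^{\,b/N_x}=Q_{x,b}(z)+c_{x,b}\,z^{-1}+O(z^{-2}).$$
Let $\xi_x=u_x^{1/N_x}$, so that the gluing is $\xi_x=s^{1/N_x}R_x^{1/N_x}$. Let $Z'$ be the set of $x\in Z$ with $R_x\neq z^{N_x}$.

\begin{lemma}\label{lm:faber}
Let $\psi\neq0$ be holomorphic on $C$, and write $w_x=a_x\xi_x^{b_x}+\cdots$ with $a_x\neq0$.
\begin{enumerate}
\item[(a)] Let $\psi=\alpha_\sigma$. Define a function on $\Sigma$ to be $a_xQ_{x,b_x}$ on the critical points of $R_x$ if $x$ minimizes $b_x/N_x$ in $Z'$, and to be $0$ elsewhere. This function lies in the span of $1$ and $v^\sigma$.
\item[(b)] Let $\psi$ be a linear combination of the $\alpha_\tau$ with $\tau\neq\sigma$. Suppose that $N_x$ and $b=b_x$ are constant on $Z'$, and write $\alpha_\sigma=(a'_x+\cdots)\,d\xi_x$. Then
$$\sum_{x\in Z'}a_x\,a'_x\,c_{x,b}=0 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eps=s^{1/N_x}$. If $w_x=\sum_mA_m\xi_x^m$, take $\varphi=\sum_mA_m\eps^mQ_{x,m}$. On $\gamma_x$ we have $1/z=\eps/\xi_x+O(\eps^3)$. The coefficient of $z^{-i}$ in $R_x^{m/N_x}$ grows at most exponentially in $m+i$. So the series converges, and
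$$\varphi-w_x=-a_xc_{x,b_x}\frac{\eps^{b_x+1}}{\xi_x}+O(\eps^{b_x+2})\quad\text{on }\gamma_x .$$
At a critical point $p$ we have $\varphi(p)=a_x\eps^{b_x}Q_{x,b_x}(p)+O(\eps^{b_x+1})$. If $x\notin Z'$, then $\varphi=w_x$ and $\varphi(p)=0$. Part (a) is now the leading term of Lemma~\ref{lm:key}(c), and part (b) is the leading term of Lemma~\ref{lm:key}(a) with $\beta=\omega_\sigma$.
\end{proof}

\begin{lemma}\label{lm:nocubic}
If $|\Sigma|\geq3$, there is no such collapse.
\end{lemma}

\begin{proof}
Call $x\in Z$ a \emph{collision point} if $R_x$ has at least two distinct critical points. It then has at least two distinct critical values. Either there is one collision point, or there are two and $C\in\cH(2,2)$. In both cases a collision point $x$ has $N:=N_x=\max_{y\in Z}N_y$, and $N\in\{3,4,5\}$.

Let $\sigma,\tau$ be the two embeddings other than the identity. The forms $\omega_0,\alpha_\sigma,\alpha_\tau$ are a basis of the holomorphic forms on $C$, so we may assume that $\alpha_\sigma(x)\neq0$. Normalize $v$ to have mean zero on the critical points of $R_x$. Here and below, means and sums count multiplicities.

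Apply Lemma~\ref{lm:faber}(a) to $\alpha_\sigma$. Since $Q_{y,1}=z$, the resulting function has mean zero on the critical points of every $R_y$, and it is nonconstant on those of $R_x$. It is therefore a nonzero multiple of $v^\sigma$. This has three consequences.
\begin{itemize}
\item $v$ vanishes at the zeros that do not collide, so $Z'$ is the set of collision points.
\item $\alpha_\sigma$ is nonzero at every collision point.
\item At each collision point, the critical points are proportional to the real numbers $v^\sigma_p$.
\end{itemize}
In particular $c_{x,1}=-\sum z(p)^2/(2N-4)$ is nonzero.

\case{Two collision points.} We have $R_x=z^3-3h^2z$ and $R_y=z^3-3h'^2z$. So $v$ is proportional to $(1,-1,\ell,-\ell)$, where $\ell=(h'/h)^3\in\bk$. Let $a_x,a_y$ and $a'_x,a'_y$ be the leading coefficients for $\alpha_\tau$ and $\alpha_\sigma$. We have just shown that $a'_yh'/(a'_xh)=\ell^\sigma$.

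Suppose that $\alpha_\tau$ is nonzero at $x$ or at $y$. The same argument shows that it is nonzero at both and that $a_yh'/(a_xh)=\ell^\tau$. Lemma~\ref{lm:faber}(b) then gives $1+\ell^\sigma\ell^\tau=0$. Thus $\ell=-\ell\ell^\sigma\ell^\tau$ is rational and $\ell^2=-1$, which is absurd.

So $\alpha_\tau$ and $\omega_0$ both vanish at $x$ and $y$. Then $C$ has a hyperelliptic involution exchanging $x$ and $y$, and $b_x=b_y=2$ for $\alpha_\tau$. We have $Q_{x,2}(\pm h)=-h^2$, so Lemma~\ref{lm:faber}(a) gives $a_xh^2=a_yh'^2$. The involution changes the sign of both $w$ and $u$, hence of $w^3/u^2$, so $a_y^3=-a_x^3$. Again $\ell^2=-1$.

\medskip
From now on there is one collision point $x$, and we drop it from the notation. Let $b$ be the exponent $b_x$ of $\alpha_\tau$. Lemma~\ref{lm:faber}(b) gives $c_b=0$, so $b\geq2$.

\case{Case $b=2$.} By Lemma~\ref{lm:faber}(a), the polynomial $Q_2=z^2+2c_1$, extended by zero to the other zeros, equals $B_0+B_1v^\tau$ for some constants $B_0,B_1$. Its mean on the critical points is
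$$B_0=\Big(\frac1{N-1}-\frac1{N-2}\Big)\sum z(p)^2\neq0 .$$
A zero that does not collide would give $B_0=0$. So there is none, and $N=5$.

The equation $c_2=0$ says that $R$ has no $z^2$ term. Hence $z\mapsto-z$ permutes the critical points, and $v$ and $v^\tau$ are odd. As $Q_2$ is even, $B_1=0$. Then $z^2$ is constant on $\Sigma$, contrary to $|\Sigma|\geq3$.

\case{Case $b\geq3$.} Two independent forms vanish to order at least two at $x$. So $C$ is hyperelliptic, $x$ is a Weierstrass point, and nonzero holomorphic forms vanish there to order $0$, $2$, or $4$. Thus $N$ is $3$ or $5$.

If $N=3$, some combination of $\alpha_\tau$ and $\omega_0$ vanishes to order four, and Lemma~\ref{lm:faber}(b) gives $c_5=0$. But for $R=z^3-3h^2z$ we have $c_5=\binom{5/3}{3}(-3h^2)^3\neq0$.

If $N=5$, then $b=3$. Write $R'=5(z^4+e_2z^2-e_3z+e_4)$. Then
$$Q_3=z^3+e_2z-\tfrac32e_3,\qquad c_3=3e_4-\tfrac13e_2^2 .$$
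So the elementary symmetric functions of the four numbers $v_p^\sigma$ satisfy
\begin{equation}\label{eq:e4}
9e_4=e_2^2 .
\end{equation}
By conjugation, those of the four numbers $v^\tau_p$ satisfy the same equation.

Rescale $z$ so that the critical points are real and $e_2=-3$. They are then the roots of $z^4-3z^2-4hz+1$, with $h$ real. On these roots $Q_3=-1/z+\text{const}$, and $1/z$ has mean $h$. By Lemma~\ref{lm:faber}(a), $v^\tau$ is proportional to $1/z-h$. The second and fourth symmetric functions of the numbers $1/z-h$ are $-3-6h^2$ and $1-3h^2-3h^4$. They satisfy \eqref{eq:e4} only if $h=0$.

For $h=0$, the polynomial $R$ is an affine function of $z^5-5z^3+5z$, which has four critical points and two critical values. So $v^\sigma$ takes four values while $v$ takes two, a contradiction.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:cubic}}

Choose $\cM$ with cubic field and with as few zeros as possible. By Theorem~\ref{thm:twozeros}, $|\Sigma|\geq3$. Shrinking the forest of Lemma~\ref{lm:forest} gives a surface of genus three with fewer zeros. If $\dim V=1$, this degeneration yields a collapse that contradicts Lemma~\ref{lm:nocubic}.

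If $\dim V\geq2$, let $\cM'$ be the affine manifold given by Theorem~\ref{thm:boundary}. Its tangent space projects onto $L$, so $\cM'$ has rank one and field of definition $\bk$. Its tangent space also contains the nonzero vectors of $V$ parallel to the face $F$, so $\cM'$ is not a closed orbit. This contradicts the choice of $\cM$. \qed

\section{Getting a Prym Involution}\label{sec:prym}

From now on $\bk$ is quadratic and $\sigma$ is its nontrivial automorphism. Given a collapse, we write $\alpha=\alpha_\sigma$.

\begin{proposition}\label{prop:prym}
If $|\Sigma|\geq3$, then every surface in $\cM$ has a Prym involution whose invariant cohomology is $W$.
\end{proposition}

\begin{lemma}\label{lm:loop}
We have $\dim V\leq2$, and $\cM$ has a degeneration whose vanishing cycles span a line in homology. If $\dim V=2$, it can be chosen so that $C$ is connected and its orbit is not closed. If $\dim V=1$ and $C$ is connected, then the orbit of $C$ is closed.
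\end{lemma}

\begin{proof}
The abelian surfaces $A$ lie in the image $Y$ of a Hilbert modular surface in a moduli space of polarized abelian surfaces. The closure $\overline Y$ in the Satake compactification adds only finitely many points. By the Torelli theorem, the algebraic map
$$(A,j(E)):\cM/\C^*\to Y\times\C$$
has finite fibers. So the closure $\cB$ of its image in $\overline Y\times\mathbb P^1$ has dimension $1+\dim V$. It follows that $\dim V\leq2$, with equality only if $\cB=\overline Y\times\mathbb P^1$.

By Theorem~\ref{thm:exponent}, the set $\cB\cap\{j=\infty\}$ is nonempty of dimension $\dim V\geq1$. It therefore contains a point $(A_0,\infty)$ with $A_0\in Y$. Choose an algebraic curve in $\cM/\C^*$ approaching this point. Take the stable limit, scaling $\omega$ so that its limit is nonzero. The logarithm of the local monodromy vanishes on $H_1(A)$ and not on $H_1(E)$, and its image is spanned by the vanishing cycles. So these span a line in $H_1(E)$, and their $\omega$-periods vanish. This is the required degeneration.

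The Jacobian of $C$ is isogenous to $A_0$, and $\omega_0$ is an eigenform. If $\dim V=2$, then $A_0$ can be any point of $Y$, and a very general choice has the stated properties. If $\dim V=1$, then by Lemma~\ref{lm:structure} the surfaces $gC$ all lie over the curve $\cB\cap\{j=\infty\}$. They cannot be dense in an eigenform locus, and Theorem~\ref{thm:genus2}(b) applies.
\end{proof}

Fix such a degeneration. The surface $C$ has total genus two. The graph whose vertices are the components of $C$ and the $U_j$, and whose edges are the points of $Z$, has exactly one cycle. Let $\gamma$ be one of the curves $\gamma_x$ on this cycle. Let $\eta$ be the holomorphic form with class in $W\otimes\C$ and $\int_\gamma\eta=2\pi i$.

\begin{lemma}\label{lm:torsion}
The forms $\eta$ converge on $C\setminus Z$ to a form $\eta_0$ with imaginary periods. Its poles are the points of the cycle, and they are simple with residues $\pm1$. The residue divisor of $\eta_0$ has finite order $\nu$ in the Jacobian of $C$, and $\nu$ is unchanged when $C$ is replaced by $gC$. If $\nu\leq2$, then the conclusion of Proposition~\ref{prop:prym} holds.
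\end{lemma}

\begin{proof}
The Poincar\'e dual $\gamma^*$ of $\gamma$ lies in $W$. Let $\gamma'$ be a closed curve crossing $\gamma$ once. There is a rational class $\vartheta\in W$ with $\vartheta(\gamma)=1$ and $\vartheta(\gamma')=0$, and $[\eta]-2\pi i\vartheta$ is a multiple of $\gamma^*$. So the periods of $\eta$ on curves in $C\setminus Z$ are those of $2\pi i\vartheta$. These curves span a subspace containing a Lagrangian. Hence $\eta$ is a fixed combination of normalized differentials, and it converges as stated.

A multiple $\nu\eta_0$ is the logarithmic derivative of a meromorphic function exactly when $\nu\vartheta$ is integral on $C\setminus Z$. This identifies $\nu$ and shows that it is independent of $g$. The group $H_1(X;\Z)$ is generated by $\gamma'$ and curves in $C\setminus Z$. Thus $\nu\vartheta$ and $\gamma^*$ are integral classes in $W$ with intersection number $\pm\nu$, and Lemma~\ref{lm:basic}(b) applies.
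\end{proof}

\subsection{A Surface of Genus Two}

\begin{lemma}\label{lm:genus2limit}
If $|\Sigma|\geq3$ and $C$ is connected, then $\nu=2$.
\end{lemma}

\begin{proof}
The cycle passes through two distinct points $x,y\in C$. The class of $x-y$ has order $\nu$ on $gC$ for every $g$, and this property passes to limits of $(gC,x,y)$. By Theorem~\ref{thm:genus2}(b), to compute $\nu$ we may assume that the orbit of $C$ is closed, and that $C\in\cH(2)$ if the original orbit was not closed.

Only finitely many pairs of points on $C$ have a difference of order $\nu$. So $x$ and $y$ have finite orbits under the affine group. If both are Weierstrass points, then $\nu=2$. By Theorem~\ref{thm:genus2}, the only other possibility is that the original surface $C$ lies in the orbit of the decagon form and that $x$, say, is a zero. Then $\dim V=1$ by Lemma~\ref{lm:loop}, and we have a collapse. We show that this cannot happen.

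Let $R$ be the rational function with poles at $x$ and $y$, placed at $z=\infty$ and $z=0$. The forms $\alpha$ and $\omega_0$ have no common zero. We take $\psi=\alpha$.

\case{Case 1: $y$ is a Weierstrass point.} Write $R=(z+a)^2+b/z+c$ with $b\neq0$. Regard $w_x$ as a power series in $u_x^{1/2}$, and scale $\alpha$ so that its linear coefficient is $1$. Put
$$\varphi=w_x\big(s^{1/2}(z+a)\big)+w_y(sb/z).$$
At the other zero $x'$ of $\omega_0$ the rational function is $z^2+\text{const}$, and there we put $\varphi=w_{x'}(s^{1/2}z)$. The differences $\varphi-w$ are $O(s)$ on $\gamma_x$ and $\gamma_{x'}$, and $s^{1/2}a+O(s)$ on $\gamma_y$.

Lemma~\ref{lm:key}(a) with $\beta=\eta$ gives $a=0$. The critical values of $R$ are then $c+3z^2$, where $z^3=b/2$. They form an equilateral triangle, although they must be real.

\case{Case 2: $y$ is the other zero.} After scaling $z$ we have
$$R=e\big((z+a)^2-(1/z+b)^2\big)+c .$$
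Regard $w_x$ and $w_y$ as power series in $(u_x/e)^{1/2}\approx s^{1/2}z$ and $(-u_y/e)^{1/2}\approx s^{1/2}/z$. The hyperelliptic involution exchanges $x$ and $y$ and changes the sign of $w^2/u$, so the two linear coefficients agree up to sign. Replacing $z$ by $iz$ changes this sign. We may thus assume that both coefficients equal $1$. Put
$$\varphi=w_x\big(s^{1/2}(z+a)\big)+w_y\big(s^{1/2}(1/z+b)\big).$$
The differences $\varphi-w$ are $s^{1/2}b+O(s)$ on $\gamma_x$ and $s^{1/2}a+O(s)$ on $\gamma_y$. Lemma~\ref{lm:key}(a) with $\beta=\eta$ gives $a=b$. Lemma~\ref{lm:key}(c), applied to $\varphi-s^{1/2}a$, then shows that $Q=z+1/z$ is an affine function of $v^\sigma$ on $\Sigma$.

Since $|\Sigma|\geq3$, the function $Q$ is not constant on $\Sigma$. So $v^\sigma$ is an affine function of $Q$. Now $R-c$ is odd under $z\mapsto1/z$, and this map permutes $\Sigma$ and preserves $Q$. It therefore preserves $v^\sigma$ and $v$, which forces $v\equiv c$. This is a contradiction.
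\end{proof}

\subsection{Two Tori}

Suppose that $C=E_1\sqcup E_2$ with $E_i=\C/\Lambda_i$. Then $\dim V=1$ by Lemma~\ref{lm:loop}, and we have a collapse. All the poles of the $R_j$ are simple.

\begin{lemma}\label{lm:lattices}
There is an irrational $\theta\in\bk$ such that $\Lambda_2$ is commensurable with $\theta\Lambda_1$. Up to scale, $\alpha$ equals $du$ on $E_1$ and $\rho\,du$ on $E_2$, where
$$\rho=\theta^\sigma/\theta=-\Area(E_1)/\Area(E_2).$$
\end{lemma}

\begin{proof}
The plane $L$ is the graph of an isomorphism $M:H^1(E_1;\R)\to H^1(E_2;\R)$ defined over $\bk$, and $L^\sigma$ is the graph of $M^\sigma$. Since $L^\sigma\otimes\C$ contains a holomorphic form, the class of $du$ on $gE_1$ is an eigenvector of $M^{-1}M^\sigma$ for every $g$. So $M^\sigma=\rho M$ for a scalar $\rho\neq1$ of norm one. Write $\rho=\theta^\sigma/\theta$; then $M/\theta$ is rational. The formula with areas expresses the orthogonality of $L$ and $L^\sigma$.
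\end{proof}

In particular, the two tori have the same periodic directions, and in each of them the ratio $c_2/c_1$ of the circumferences is irrational. Up to exchanging the tori, there are three configurations.
\begin{enumerate}
\item[I)] There is one sphere, with poles $x,y\in E_1$ and $o\in E_2$.
\item[II)] There is a slit joining $x,y\in E_1$, and a slit joining $o_1\in E_1$ to $o_2\in E_2$.
\item[III)] There are slits joining $x_1$ to $x_2$ and $y_1$ to $y_2$, where $x_i,y_i\in E_i$.
\end{enumerate}

\begin{lemma}\label{lm:torilimit}
Configuration I does not occur. In Configurations II and III we have $\nu=2$.
\end{lemma}

\begin{proof}
Fix $i\in\{1,2\}$. The form equal to $du$ on $E_i$ and to $0$ on the other torus is a combination of $\omega_0$ and $\alpha$, so its class pairs to zero with $\eta$. Apply Lemma~\ref{lm:key}(a) with $\varphi=0$ and divide by $s$. Writing $R$ for the function equal to $R_j$ on $S_j$, we get
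\begin{equation}\label{eq:Reta}
\sum_{x\in Z\cap E_i}\int_{\gamma_x}R\,\eta=0 .
\end{equation}
We may replace each $\gamma_x$ by a fixed small circle around the corresponding pole in $S_j$.

Let $\eta_j$ be the form on $S_j$ with at most simple poles, at the poles of $R_j$, that has the same periods as $\eta$. It does not depend on $s$. Let $P_x$ be the polar part of $R_j$ at $x$, and let $k_x$ be the constant term of $\eta_0/du$ at $x$. By Cauchy's formula, $\eta-\eta_j$ is a sum of integrals over the curves $\gamma_x$. The coordinate $sP_x$ equals $u_x+O(s)$ on $\gamma_x$, and in this coordinate the term coming from $\gamma_x$ converges to the regular part of $\eta_0$ at $x$. Hence, on compact subsets of $S_j$ that avoid the poles,
$$\eta=\eta_j+s\sum_xk_x\,dP_x+o(s).$$

In Configuration I take $i=2$. The constant term of \eqref{eq:Reta} says that $\Res_o(R\,\eta_j)=0$. This is false, because $R$ has a simple pole at $o$ and $\eta_j$ has no zeros.

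On a slit with poles $x,x'$ and parameter $\ell$, we have
$$\Res_x\big(R\,(k_x\,dP_x+k_{x'}\,dP_{x'})\big)=\ell^2(k_{x'}-k_x)/4 .$$
The two terms from a slit with both poles in $E_1$ cancel. So the term of order $s$ in \eqref{eq:Reta} gives
\begin{equation}\label{eq:order2}
\sum\ell^2(k_{x'}-k_x)=0,
\end{equation}
where the sum is over the slits joining a point $x\in E_1$ to a point $x'\in E_2$.

\case{Configuration II.} On $E_2$ the form $\eta_0$ is holomorphic with imaginary periods, so it is zero. Equation \eqref{eq:order2} becomes
$$\zeta^*(o_1-x)=\zeta^*(o_1-y).$$
Stretch a direction in which $x$ and $y$ have different heights. By \eqref{eq:zeta}, one of the two arguments has height zero, and both limits vanish. That argument has order two, so both sides vanish for every $g$. By \eqref{eq:zeta} again, the other argument has height $0$ or $\frac12$ in every periodic direction, so it has order two as well. Hence $x-y$ has order two.

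\case{Configuration III.} The points $\xi_i=x_i-y_i$ are torsion by Lemma~\ref{lm:torsion}. Both slits have the same value of $k_{x'}-k_x$, and each $\ell^2$ is positive. So \eqref{eq:order2} becomes
$$\zeta_1^*(\xi_1)+\zeta_2^*(\xi_2)=0 .$$
Stretch any periodic direction. By \eqref{eq:zeta}, the imaginary parts of the two terms tend to rational multiples of $\pi/c_1$ and $\pi/c_2$. As $c_2/c_1$ is irrational, both of these limits vanish. So each $\xi_i$ has height $0$ or $\frac12$ in every periodic direction, and it has order two.
\end{proof}

Proposition~\ref{prop:prym} follows from Lemmas~\ref{lm:torsion}, \ref{lm:genus2limit}, and \ref{lm:torilimit}.

\subsection{Proof of Theorem~\ref{thm:main}: Part I}\label{sec:partI}

By Propositions~\ref{prop:cubic} and \ref{prop:prym}, the surfaces in $\cM$ have a Prym involution $J$ with Prym variety $A$. By Theorem~\ref{thm:filip} they are Prym eigenforms. The elements of $V$ are odd under $J$. The odd functions on $\Sigma$ form a space of dimension one in $\cH(2,1^2)$ and of dimension two in $\cH(1^4)$. If $V$ is this whole space, then $\cM$ has the dimension of the Prym eigenform locus, so it is a component of that locus. This proves the theorem unless $\cM\subset\cH(1^4)$ and $\dim V=1$.

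\section{Prym Eigenforms in the Principal Stratum}\label{sec:principal}

Assume that $\cM\subset\cH(1^4)$ and $\dim V=1$. We use the collapse given by Lemma~\ref{lm:loop}, with $v$ chosen to be odd. The involution $J$ acts on the whole construction and changes the sign of $R$. It acts by $-1$ on $H^1(C)=L\oplus L^\sigma$. So it is the hyperelliptic involution if $C$ is connected, and it is an involution with derivative $-1$ of each torus otherwise. It preserves $\eta_0$, so it fixes every point of $Z$ on the cycle.

\subsection{A Surface of Genus Two}

\begin{lemma}\label{lm:notconnected}
The surface $C$ is not connected.
\end{lemma}

\begin{proof}
Suppose that it is. By Lemma~\ref{lm:loop}, its orbit is closed. The cycle passes through two Weierstrass points $x,y$, and $Z$ consists of these points and the zeros of $\omega_0$. We take $\psi=\alpha$, which is nonzero at the zeros of $\omega_0$. Put $\eps=s^{1/3}$.

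\case{Case 1: $C\in\cH(2)$ and $x$ is the zero.} Here $R=z^3+az+b/z$. If its critical points are $\pm z_1,\pm z_2$, then $a=-3(z_1^2+z_2^2)$ and $b=-3z_1^2z_2^2$. The critical values $v_i=R(z_i)$ satisfy
$$v_1\pm v_2=-2(z_1\pm z_2)^3 .$$
Regard $w_x$ as a power series in $u_x^{1/3}$, and put $\varphi=w_x(\eps z)+w_y(sb/z)$. The differences $\varphi-w$ are $O(\eps^2)$. By Lemma~\ref{lm:key}(c), $(z_1,z_2)$ is proportional to $(v_1^\sigma,v_2^\sigma)$.

So the nonzero number $m=(v_1-v_2)/(v_1+v_2)\in\bk$ satisfies $m=(m^\sigma)^3$. Conjugating gives $m=m^9$, so $m^\sigma=\pm1$. Then $z_1z_2=0$, which is impossible.

\case{Case 2: $C\in\cH(2)$ and its zero $o$ is not $x$ or $y$.} There is a slit joining $x$ and $y$, and a cubic polynomial $z^3+az$ at $o$. Put $\varphi=w_o(\eps z)$ on the latter. The differences $\varphi-w$ are $O(\eps^2)$. The values of $\varphi$ have exact order $\eps$ at the two zeros near $o$, and are $O(s)$ on the slit. By Lemma~\ref{lm:key}(c), $v^\sigma$ vanishes on the slit. This is impossible, since a slit has two distinct critical values.

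\case{Case 3: $C\in\cH(1,1)$.} By Theorem~\ref{thm:genus2} we may choose $g$ so that $C$ is the curve $\mathsf y^2=\mathsf x^6-\mathsf x$ and $\omega_0=d\mathsf x/\mathsf y$. The forms $\mathsf x^i\,d\mathsf x/\mathsf y$, for $i=0,1,2$, are eigenvectors of an automorphism of order five, with distinct eigenvalues. Since $\alpha$ is orthogonal to $\omega_0$, we may take $f=\alpha/\omega_0=\mathsf x$. Each of $f(x)$ and $f(y)$ is $0$ or a fifth root of unity, and they are distinct. Hence
\begin{equation}\label{eq:fxfy}
f(x)\pm f(y)\neq0 .
\end{equation}

Let $p,Jp$ be the zeros on the slit, and let $q,Jq$ be the other two. Scale $v$ so that $v=(1,-1,\ell,-\ell)$ in this order. Apply Lemma~\ref{lm:key}(b) to $r=(-\ell^\sigma,\ell^\sigma,1,-1)$, and take the odd part of the resulting forms. The limit $\beta_0$ is odd, so it has no residue at $x$ or $y$. It pairs to zero with $\bar\alpha$, so the symmetry of order five gives
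$$\beta_0=(B\mathsf x^2+B')\,d\mathsf x/\mathsf y,\qquad B\neq0 .$$

At a zero $o$ of $\omega_0$ the rational function is $z^2\pm\ell$, and we put $\varphi=w_o(s^{1/2}z)$. Then $\varphi(q)=\varphi(Jq)=0$, and $\varphi-w_o=\mp s\ell f+O(s^2)$ on $\gamma_o$. The form $f\beta_0$ has no residue at $\mathsf x=\infty$. So by \eqref{eq:slit}, the term of order $s$ in Lemma~\ref{lm:key}(a) gives $\ell^\sigma(f(x)+f(y))=0$. Hence $\ell=0$.

Now $\varphi=w_o$ exactly, and the left side of Lemma~\ref{lm:key}(a) is zero. By \eqref{eq:slit}, the term of order $s^2$ gives
$$B\,\big(f(x)-f(y)\big)\big(f(x)^2-f(y)^2\big)=0,$$
contrary to \eqref{eq:fxfy}.
\end{proof}

\subsection{Two Tori}

By Lemmas~\ref{lm:torilimit} and \ref{lm:notconnected}, the collapse consists of two tori and two slits, and $J$ fixes every point of $Z$. Scale $v$ so that the slits have parameters $1$ and $\ell\neq0$. Let $p$ and $q$ be the zeros on these slits with $v_p=1$ and $v_q=\ell$. For odd $\varphi$, Lemma~\ref{lm:key}(c) says that
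\begin{equation}\label{eq:pq}
\varphi(q)-\ell^\sigma\varphi(p)=O\big(\max_x\sup\nolimits_{\gamma_x}|\varphi-w_x|\big).
\end{equation}

\begin{lemma}\label{lm:notII}
Configuration II does not occur.
\end{lemma}

\begin{proof}
Let $p$ lie on the slit with both poles in $E_1$, and take $\psi=\alpha$. By \eqref{eq:slit}, the term of order $s$ in \eqref{eq:pq} gives $(1+\rho)/2=\ell^\sigma/\ell$. Taking norms, and using $\rho^\sigma=1/\rho$, we get $(1+\rho)^2=4\rho$. This is impossible because $\rho<0$.
\end{proof}

\begin{lemma}\label{lm:III}
In Configuration III, either $\ell=\pm1$, or the collapse consists of the surfaces described in Theorem~\ref{thm:silver}, up to the action of $\GL$.
\end{lemma}

\begin{proof}
Let the slit at $x_1,x_2$ have parameter $1$, and let the slit at $y_1,y_2$ have parameter $\ell$. The points $\xi_i=x_i-y_i$ have order two. Put $e_i=\wp_i(\xi_i)$.

\case{Step 1: expansion to third order.} On each slit let $\varphi_0=\lambda+\rho\mu$. By \eqref{eq:slit0},
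$$\varphi_0=u-\frac{(1-\rho)s^2}{4u}+O(s^4)\ \text{ on }\gamma_{x_1},\qquad \varphi_0=\rho u+\frac{(1-\rho)s^2}{4u}+O(s^4)\ \text{ on }\gamma_{x_2}.$$
The same formulas hold on $\gamma_{y_1}$ and $\gamma_{y_2}$, with $s^2$ replaced by $s^2\ell^2$. To match the polar terms, define
$$\psi'=(-1)^{i-1}\big(\wp_i(u-x_i)+\ell^2\wp_i(u-y_i)+(1+\ell^2)G_i\big)\,du\quad\text{on }E_i ,$$
and put $\psi=\alpha+\frac14(1-\rho)s^2\psi'$. We use the odd primitives at the points of $Z$.

The form $(\wp_i+G_i)\,du$ is cohomologous to $-\pi\,d\bar u/\Area(E_i)$. By Lemma~\ref{lm:lattices}, $\psi'$ is therefore cohomologous on $C$ to a multiple of $\bar\alpha$. As $J$ fixes $Z$ pointwise, an odd class in $H^1(C,Z)$ is determined by its absolute periods. Hence $[\psi]\in T^\sigma\otimes\C$.

On each slit let $h_1,h_2$ be the regular parts of the primitives of $\psi'$ at its two poles, and put
$$\varphi=\varphi_0+\tfrac14(1-\rho)s^2\big(h_1(\lambda)+h_2(\mu)\big).$$
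All the differences $\varphi-w$ are now $O(s^4)$. With $e=e_1-e_2$ and $G=G_1-G_2$, we find
\begin{align*}
\varphi(p)&=\frac s2\Big(1+\rho+\tfrac14(1-\rho)s^2\big(\ell^2e+(1+\ell^2)G\big)\Big)+O(s^5),\\
\varphi(q)&=\frac{s\ell}2\Big(1+\rho+\tfrac14(1-\rho)s^2\big(e+(1+\ell^2)G\big)\Big)+O(s^5).
\end{align*}
The terms of orders $s$ and $s^3$ in \eqref{eq:pq} give
\begin{equation}\label{eq:final}
(\ell-\ell^\sigma)(1+\rho)=0,\qquad B_1e_1+B_2G_1=B_1e_2+B_2G_2,
\end{equation}
where
$$B_1=\ell(1-\ell\ell^\sigma),\qquad B_2=(\ell-\ell^\sigma)(1+\ell^2).$$

\case{Step 2: the lattices.} Assume that $\ell\neq\pm1$. Then $B_1$ and $B_2$ are not both zero. Stretch a periodic direction. By \eqref{eq:wp}, the second equation in \eqref{eq:final} becomes
\begin{equation}\label{eq:n}
\frac{n_1}{c_1^2}=\frac{n_2}{c_2^2},\qquad n_i=\begin{cases}B_2+2B_1&\text{if $\xi_i$ has height zero,}\\ B_2-B_1&\text{otherwise.}\end{cases}
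\end{equation}
Both alternatives occur for $\xi_1$, so there is a direction with $n_1\neq0$. Since $c_1\neq c_2$, the numbers $B_2+2B_1$ and $B_2-B_1$ are nonzero, distinct, and of the same sign. In particular $B_2\neq0$, so $\ell$ is irrational. By \eqref{eq:final} we get $\rho=-1$, and the tori have equal area.

It also follows from \eqref{eq:n} that in each periodic direction exactly one of $\xi_1,\xi_2$ has height zero. The ratio $c_2/c_1$ takes exactly two values, according to which one it is.

By the theorem of elementary divisors, we may choose $g$, and rescale $\theta$ by a rational number, so that
$$\Lambda_1=\Z^2,\qquad\Lambda_2=\theta(\Z\oplus m\Z),\qquad\theta>0 ,$$
for some positive integer $m$. In the direction of a primitive vector $(a,b)$ we have $c_2/c_1=\theta m/\gcd(b,m)$. This takes exactly two values, so $m$ is prime. On the other hand, $\xi_1$ has height zero for exactly one of the three nonzero classes of $(a,b)$ modulo $2$. Hence $m=2$, and this class is the one with $b$ even.

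Thus $\xi_1=(\frac12,0)$. The point $\xi_2$ has height zero for the vertical direction, so $\xi_2=(0,\theta)$. Equality of the areas gives $\theta=1/\sqrt2$.

\case{Step 3: the slits.} In the horizontal direction, \eqref{eq:n} reads $B_2+2B_1=2(B_2-B_1)$. So $B_2=4B_1$, that is,
$$(\ell-\ell^\sigma)(\ell+1/\ell)=4(1-\ell\ell^\sigma).$$
The right side is rational, so $\ell+1/\ell$ has trace zero. This means that $\ell^\sigma=-\ell$ or $\ell\ell^\sigma=-1$. The first alternative turns the equation into $2(1+\ell^2)=4(1+\ell^2)$, which is false. The second turns it into $(\ell+1/\ell)^2=8$, so $|\ell|=\sqrt2\pm1$.

The translations by $\xi_1$ and $\xi_2$ exchange the positions of the two slits. So both values give the family in Theorem~\ref{thm:silver}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}: Part II, and of Theorem~\ref{thm:silver}}

By Section~\ref{sec:partI} we may assume that $\cM\subset\cH(1^4)$ has dimension three. By Lemmas~\ref{lm:torilimit}, \ref{lm:notconnected}, and \ref{lm:notII}, it has a collapse in Configuration III. Recall that the surfaces of a collapse fill an open subset of the irreducible variety $\cM$.

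If $\ell=\pm1$, the translations by $\xi_1$ and $\xi_2$ define a translation involution of $X(g,s)$ without fixed points. So $\cM$ consists of unramified double covers of surfaces in $\cH(1,1)$. The cohomology of the quotient is $L\oplus L^\sigma$, so the quotient is an eigenform of nonsquare discriminant. The locus of such covers has dimension three, and $\cM$ is a component of it.

Otherwise, by Lemma~\ref{lm:III}, an open subset of $\cM$ consists of $\GL$-images of the surfaces in Theorem~\ref{thm:silver}. At most one affine manifold has this property.

Finally, apply this dichotomy to $\cS$, which satisfies our hypotheses by Proposition~\ref{prop:silver}. An unramified double cover of a curve of genus two is hyperelliptic, and the general member of $\cS$ is not. So $\cS$ falls under the second alternative, and it is the only affine manifold that does. This proves both theorems. \qed

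\end{document}
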